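# A prime number theorem for pseudo-Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a finite version of Ratner's shearing argument for orbits sampled along very sparse progressions. Together with the subspace theorem it gives bilinear sum estimates up to $N^{1/3}$. We deduce that every orbit of the unstable flow of a pseudo-Anosov map is equidistributed at prime times, provided that the dilatation is neither a Pisot nor a Salem number.

## 1. Introduction

The subject of this note is the behaviour of deterministic flows at prime times. A system $(X,T,\mu)$ satisfies a prime number theorem if, for every $x$ and every $f\in C(X)$,
$$\frac1{\pi(N)}\sum_{p\le N}f(T^px)\to\int f\,d\mu .\tag{1.1}$$
Up to local factors this is known for rotations (Vinogradov), nilsystems [G-T], the Morse sequence and other automatic sequences [M-R], [Mu], the Zeckendorf sum of digits [D-M-S], certain rank one systems [B] and analytic skew products [K-L-R]. Each of these proofs exploits an underlying rotation, an odometer or long periodic stretches.

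Bourgain, Sarnak and Ziegler [B-S-Z] used Ratner's joinings theorem to prove that horocycle flows are disjoint from the Möbius function. They observed that this method gives no rate and so does not reach the primes. For horocycle flows (1.1) is still open (see [S-U], [F-K-R] for partial results), and we do not settle it. Our aim is to make the joinings method reach the primes for their counterparts in surface dynamics, the unstable flows of pseudo-Anosov maps.

Let $X$ be a compact translation surface with normalized area $\mu$ and horizontal flow $h_s$. Suppose that $X$ has an affine automorphism $\varphi$ with derivative $\operatorname{diag}(\theta,\theta^{-1})$, $\theta>1$. We assume throughout that
$$\theta\text{ has a Galois conjugate }\theta'\ne\theta\text{ with }|\theta'|>1,\tag{1.2}$$
that is, $\theta$ is neither Pisot nor Salem.

**Theorem 1.** *For every $\tau>0$ and $f\in C(X)$,*
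$$\frac1{\pi(N)}\sum_{p\le N}f(h_{\tau p}x)\to\int f\,d\mu ,$$
*uniformly over all $x$ whose forward trajectory avoids the cone points.*

**Note 1.** These flows are weakly mixing [So], and no surface, direction, speed or starting point is chosen at random. For example, the Veech group of the double pentagon [Ve] contains an element of trace $(7+\sqrt5)/2$. Its dilatation $4.39\ldots$ has the conjugate $1.83\ldots$. Hence the billiard in the regular pentagon has a dense set of directions in which every infinite trajectory is equidistributed at prime times.

We work with a symbolic model. Let $\zeta$ be any primitive substitution whose Perron eigenvalue $\theta$ satisfies (1.2). Give the letters positive lengths $|a|\in\mathbb Z[\theta]$, extended additively to words, with $|\zeta(a)|=\theta|a|$. Fix $K_0>0$ and put $K_j=K_0\theta^j$.

A *tiling* is a sequence of partitions of $\mathbb R$ into intervals, the $j$-tiles for $j\ge0$. A $j$-tile of type $a$ has length $|a|K_j$, and is cut into $(j-1)$-tiles according to $\zeta(a)$. Let $T_j$ be the set of left endpoints of $j$-tiles, and $a(t)$ the corresponding types. A *tile function* is
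$$F(s)=\sum_{t\in T_0}F_{a(t)}(s-t),\qquad F_a\in C_c^\infty(\mathbb R,\mathbb R).$$
We write $m\sim M$ for $M<m\le2M$.

**Theorem 2.** *Let $F$ be a tile function of mean zero and let $\varepsilon,A>0$. Then, uniformly in the tiling,*
$$\sum_{d\le N^{1/2-\varepsilon}}\Big|\sum_{n\le N/d}F(dn)\Big|\ll \frac N{(\log N)^{A}},\tag{1.3}$$
*and for $N^\varepsilon\le M\le N^{1/3-\varepsilon}$, $L=N/M$ and $|\alpha_m|,|\beta_n|\le1$,*
$$\sum_{\substack{m\sim M\\ m\text{ prime}}}\ \sum_{n\sim L}\alpha_m\beta_nF(mn)\ll \frac N{(\log N)^{A}}.\tag{1.4}$$

**Note 2.** As in [B-S-Z], (1.4) concerns an orbit of $T^m\times T^{m'}$. There $m,m'$ are fixed. Here the orbit may have only $m^{2+\varepsilon}$ points, so there is no limiting joining to classify.

A point of this orbit has about $M^2$ possible local configurations, so configurations must recur. Following two recurrences until they separate, we find many translates of $F$ that correlate with one and the same sequence (Section 5). Sections 3 and 4 show that $F$ has too few large autocorrelations for this to happen. The ranges in Theorem 2 are just those needed by the sieve of Duke, Friedlander and Iwaniec [D-F-I].

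## Section 2. The sieve

We deduce Theorem 1 from Theorem 2. First, following [D-F-I], we show that
$$\sum_{p\le N}F(p)=o(\pi(N))\tag{2.1}$$
for tile functions of mean zero, uniformly in the tiling.

Let $z=N^{\varepsilon^2}$ and $y=N^{1/3-\varepsilon}$. Call $n$ rough if it has no prime factor below $z$. Let $\omega_0(n)$ and $\omega(n)$ count its prime divisors in $[z,y]$ and $(y,N^{1/2-2\varepsilon}]$ respectively. Put
$$\Sigma=\sum_{n\le N\text{ rough}}(1-\omega(n))F(n).$$
Expand $\omega(n)$ as a sum over primes $p\mid n$, and replace roughness by the upper bound weights of the fundamental lemma [I-K, Ch. 6], of level $N^\varepsilon$. Since $F$ is bounded, (1.3) for the moduli $d$ and $pd$ gives
$$\Sigma\ll\big(\varepsilon^{-2}e^{-1/\varepsilon}+o(1)\big)N/\log N.$$

Up to $O_\varepsilon(N/z)$, the terms with $\omega_0(n)\geq1$ contribute
$$\sum_{\substack{z\le m\le y\\ m\text{ prime}}}\ \sum_{n\le N/m\text{ rough}}\frac{1-\omega(n)}{1+\omega_0(n)}F(mn).$$
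Cut the range of $m$ into intervals $(M,M(1+\log^{-3}N)]$, and replace $n\le N/m$ by $N/(M\log^3N)<n\le N/M$. The error is $o(N/\log N)$. By (1.4), so is the resulting sum.

The remaining $n$ have at most three prime factors, all exceeding $y$. All but $O(\sqrt N)$ primes have weight 1. A product of two primes has weight 0, unless $n\le N^{1-4\varepsilon}$ or both factors exceed $N^{1/2-2\varepsilon}$. These exceptions and the products of three primes number $O(\varepsilon N/\log N)$. Letting $\varepsilon\to0$ gives (2.1).

Now take a Markov partition $\mathcal R$ for $\varphi$ [F-L-P]. The order in which the image of each rectangle crosses the others defines a primitive substitution, and the widths of the rectangles form a Perron eigenvector. The crossings of $\varphi^j\mathcal R$ by $s\mapsto h_{\tau s}x$ form a tiling. (For a singular or boundary leaf take the limit of leaves from one side.)

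Let $f\ge0$ and $\eta>0$. Replacing $\mathcal R$ by $\varphi^j\mathcal R$, we may make the rectangles as thin as we wish. Then there are $F_a$, independent of $x$, such that $F(s)\le f(h_{\tau s}x)$ and $F$ has mean at least $\int f-\eta$. Constants are tile functions, as one sees by mollifying the indicators of the tiles. So (2.1) shows that the lower limit in Theorem 1 is at least $\int f$. Applying this to $\|f\|_\infty\pm f$, for any real $f$, proves the theorem.

## Section 3. Conjugates and twisted integrals

Write $e(x)=e^{2\pi ix}$, $\|x\|=\operatorname{dist}(x,\mathbb Z)$ and $g=\deg\theta$. We use the following consequence of the subspace theorem [E, Theorem 2].

*Fix a number field embedded in $\mathbb C$, a finite set $S$ of places containing the infinite ones, $r\ge1$ and $\epsilon>0$. Let $x_1,\dots,x_r$ be integers of the field with no vanishing subsum, all of whose conjugates have modulus at most $H$. Then, with $N_S$ denoting the $S$-norm,*
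$$|x_1+\dots+x_r|\prod_iN_S(x_i)\gg H^{-\epsilon}\max_i|x_i|.\tag{3.1}$$

The next lemma improves on a logarithmic bound of Bufetov and Solomyak [Bu-So]. For related uses of the subspace theorem see [C-Z].

**Lemma 1.** *There is $\rho>0$ such that, as $t\to\infty$,*
$$\#\{0\le i<t:\|y\theta^i\|>2\rho\}/\log t\to\infty,$$
*uniformly for $y$ in a compact subset of $\mathbb R\setminus\{0\}$.*

**Proof.** Let $n_i$ be the integer nearest to $y\theta^i$. Let $P$ be the minimal polynomial of $\theta$, let $Q(X)=P(X)/(X-\theta)$, and let $E$ be the shift on sequences. The integers $b_i=(P(E)n)_i$ are bounded. For small $\rho$, $b_i$ vanishes unless $\|y\theta^l\|>2\rho$ for some $l\in[i,i+g]$.

The numbers $z_i=(Q(E)n)_i\in\mathbb Z[\theta]$ satisfy
$$z_{i+1}=\theta z_i+b_i,\qquad z_i=P'(\theta)y\theta^i+O(1),$$
and their other conjugates are $O(1)$. Fix an integer $C$ with $|\theta'|^{C-1}>\theta^3$. Suppose that at most $r$ of the $b_i$ are nonzero in
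$$z_{Ch}=z_h\theta^{(C-1)h}+\sum_{h\le i<Ch}b_i\theta^{Ch-1-i}.$$
For large $h$ the first term dominates, so it survives the removal of vanishing subsums. The norm of $z_h$ is a nonzero integer of size $O(\theta^h)$. Its conjugate $z'_h$ under $\theta\mapsto\theta'$ satisfies $|z_h'|\gg\theta^{-h}$.

Apply (3.1) in this embedding, with $S$ containing the primes dividing $\theta$ and $\epsilon=1/(2C)$. We get $1\gg_r|\theta'|^{(C-1)h}\theta^{-5h/2}$, which is false for large $h$. Thus for every $r$ and all $h\ge h_0(r)$, more than $r$ of the $b_i$ with $h\le i<Ch$ are nonzero. The lemma follows. ∎

Grouping the $0$-tiles, write $F=\sum_{t\in T_j}F_{j,a(t)}(\cdot-t)$. The function $F_{j,a}$ and its derivative are bounded and supported within $O(1)$ of $[0,|a|K_j]$. Put
$$A_j(\xi)=\max_a\frac{|\widehat F_{j,a}(\xi)|}{|a|K_j}.$$
Passing to a power of $\zeta$ preserves (1.2). So we may assume that there is $v>0$ such that every $\zeta(a)$ contains two equal letters at distance $v$. Combining the two corresponding terms gives, as in [Bu-So],
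$$A_{j+1}(\xi)^2\le e^{-c_0\|vK_j\xi\|^2}A_j(\xi)^2.\tag{3.2}$$
For $i\le j$ we also have
$$A_j\le A_iP_{i,j},\qquad P_{i,j}(\xi)=C\theta^{i-j}\sum_{a,b}\Big|\sum_te(t\xi)\Big|,$$
where $t$ runs over the positions of the $i$-tiles of type $b$ in a $j$-tile of type $a$. These are $\gg\theta^i$ apart and of size $O(\theta^j)$. Gallagher's lemma and the mean value theorem for exponential sums therefore give
$$\sum_\xi P_{i,j}(\xi)^2\ll1\tag{3.3}$$
for points $\xi$ that are $\gg\theta^{-j}$ apart in an interval of length $O(\theta^{-i})$.

**Lemma 2.** *For every $A$ we have $A_j(\xi)\ll j^{-A}(1+|\xi|)^{-4}$.*

**Proof.** Since $A_j\le A_0\ll(1+|\xi|)^{-8}$, it suffices to prove $A_j(\xi)\ll j^{-A}$ for $|\xi|\le j^A$. By Perron–Frobenius and the vanishing of the mean, $A_i(0)\ll\theta^{-ci}$. For $|\xi|<\theta^{-j/2}$ use $A_j(\xi)\le A_i(0)+O(\theta^i|\xi|)$ with $i=\lfloor j/4\rfloor$.

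Otherwise $|\xi|\asymp\theta^{-b}$ with $-O_A(\log j)\le b\le j/2$. Apply Lemma 1 with $y=vK_b\xi$, discard the $O_A(\log j)$ negative levels, and use (3.2). ∎

**Proof of (1.3).** Take $K_J\asymp N^{1-\varepsilon}$. Replace $F1_{[1,N]}$ by the sum of the $F_{J,a(t)}(\cdot-t)$ over the $J$-tiles in $[K_J,N-K_J]$. By the divisor bound the error is $O(N^{1-\varepsilon/2})$. By Poisson summation, what remains is
$$\ll N\log N\sum_{q\le N^{1/2-\varepsilon}}\frac1q\sum_{b\in\mathbb Z,\ (b,q)=1}A_J(b/q).\tag{3.4}$$
Lemma 2 disposes of $q\le(\log N)^B$, for any fixed $B$.

For larger $q\sim Q$ choose $i\le j\le J$ with $\theta^i\asymp Q^2$ and $\theta^j\asymp Q^{2+\varepsilon}$. Sum over the fractions in a unit interval $I$. By (3.3), $\sum A_i(b/q)^2\ll\sup_IA_0^2$. By a Fejér majorant and the divisor bound,
$$\sum P_{i,j}(b/q)^2\ll Q^{1-2\varepsilon}\sum_{q\sim Q}\#\{(t,t'):t-t'\in q\mathbb Z+[-1,1]\}\ll Q^{2-\varepsilon}.$$
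By Cauchy's inequality, $q\sim Q$ contributes $O(Q^{-\varepsilon/2})$ to the double sum in (3.4). Taking $B$ large completes the proof. ∎

## Section 4. Large autocorrelations are rare

**Proposition 3.** *Let $\eta,\kappa,A>0$. There is $\delta_1>0$ such that, for large $J$, $K=K_J$ and each $a$, there is a real smooth function $G=G_{J,a}$ supported in $[-K,CK]$ with the following properties.*

*(a) $|G|,|G'|\le K^\kappa$.*

*(b) $\|F_{J,a}-G\|_2^2+\|F'_{J,a}-G'\|_2^2\ll KJ^{-A}$.*

*(c) A $1$-separated set contains at most $K^\eta$ points $\Delta$ with $|\int G(s)G(s+\Delta)ds|>K^{1-\delta_1}$.*

We work on one unit interval $I$ of frequencies at a time, with bounds uniform in $I$. In this section we multiply the $A_j$ by $\langle I\rangle^4$, where $\langle I\rangle=1+\operatorname{dist}(0,I)$. Put $d\sigma=\theta^JA_J^2\,d\xi$ on $I$. A set has a *gap* at $[i,i']$ if no distance between two of its points lies in $(\theta^{-i'},\theta^{-i}]$.

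**Lemma 4.** *Suppose that $E\subset I$ has gaps at $[i_s,i_s']$, where $0\le i_1\le i_1'\le\dots\le i_r\le i_r'\le J$. Suppose also that*
$$\sum_{s\le r}\ \sum_{i_s\le j<i_s'}\|vK_j\xi\|^2\ge X\qquad(\xi\in E).$$
*Then $\sigma(E)\le C^{r+1}e^{-c_0X}$.*

**Proof.** Let $X_s(\xi)$ be the sum over the first $s$ gaps, and put $Z_s=A_{i_s'}^2e^{c_0X_s}$. We claim that $\sum Z_s\le C^{s+1}$ over any subset of $E$ whose distances exceed $\theta^{-i_s}$. This is clear for $s=0$, with $i_0=i_0'=0$.

Take a subset whose distances exceed $\theta^{-i_{s+1}}$. Choose a point $\xi_0$ maximizing $Z_s$, remove all points within $\theta^{-i_s'}$ of it, and repeat. By the gap, the chosen points are more than $\theta^{-i_s}$ apart. By (3.2) and (3.3), the sum of $Z_{s+1}$ over the points removed with $\xi_0$ is at most $CZ_s(\xi_0)$. This proves the claim.

Finally append the trivial gap $[J,J]$ and integrate over progressions of step $2\theta^{-J}$. ∎

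Call $j$ *active* for $\xi$ if $\|vK_j\xi\|>\rho$, and *quiet* if none of $j,\dots,j+k-1$ is active.

**Lemma 5.** *Given $\eta_1,A>0$, there is $k$ such that the set of $\xi$ with more than $\eta_1J$ quiet levels $j\le J-k$ has $\sigma$-measure $O(J^{-A})$.*

**Proof.** Choose $\gamma$ with $c_0\rho^2\gamma=2A+5$. For a quiet $j\ge\sqrt J$, let $i\geq0$ be the largest integer such that $[i,j)$ contains more than $\gamma\log(j+k-i)$ active levels. Put $i=-1$ if there is none. Let $E(i,j)$ be the set of $\xi$ giving this pair.

If $\xi,\xi'\in E(i,j)$ and $i<b\le j$, at most $2\gamma\log(j+k-b)$ levels $l\in[b,j+k)$ have $\|vK_l(\xi-\xi')\|>2\rho$. For large $k$, Lemma 1 then excludes $|\xi-\xi'|\in(\theta^{-b-1},\theta^{-b}]$. So $E(i,j)$ has a gap at $[i+1,j]$.

For $i\ge0$, Lemma 4 gives $\sigma(E(i,j))\ll(j+k-i)^{-2A-5}$. The set $E(-1,j)$ lies in $O(1)$ intervals of length $O(\theta^{-j})$, so its measure is $O(J^{-A-1})$ by (3.3) and Lemma 2. After discarding measure $O(J^{-A})$, we may thus assume that always $0\le i$ and $j-i\le\sqrt J$.

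Fix levels $j_1,\dots,j_r\ge\sqrt J$ that are more than $\sqrt J$ apart. The corresponding gaps are disjoint. Applying Lemma 4 and summing over $i_1,\dots,i_r$, we find that the set on which all these levels are quiet has measure at most $C(C/k)^r$.

Take $r=\lfloor J^{1/3}\rfloor$. A point with more than $\eta_1J$ quiet levels is counted for at least $(\eta_1J/2)^r$ of the at most $J^r$ tuples. These points therefore have measure at most $C(2C/(k\eta_1))^r$, which suffices for large $k$. ∎

We use Shmerkin's inverse theorem [Sh, Theorem 2.1] in the following form.

*Given $\epsilon_1,D_0>0$, there are $D\ge D_0$ and $\epsilon_2>0$ with the following property. Let $h$ be a large multiple of $D$. Let $\lambda,\nu$ be probability measures on $2^{-h}\mathbb Z/\mathbb Z$ with $\|\lambda*\nu\|_2\ge2^{-\epsilon_2h}\|\lambda\|_2$. Then, after a translation, there is a set $B$ with $\nu(B)\ge2^{-\epsilon_1h}$ which branches at no more than*
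$$(\log_2\|\lambda\|_2^{-2}+\epsilon_1h)/D$$
*indices $s<h/D$.*

Here $B$ branches at $s$ if it meets two dyadic intervals of length $2^{-(s+1)D}$ inside one of length $2^{-sD}$. The passage from this theorem to flattening follows Rossi and Shmerkin [R-S].

**Proof of Proposition 3.** Assume $\eta<1$ and put $\eta_1=\eta/400$. Take $k$ from Lemma 5 and an integer $p$ with $\cos^{2p}(\pi\rho)<\eta_1$. Define
$$\psi_j(\xi)=\prod_{i=j}^{j+k-1}\cos^{2p}(\pi vK_i\xi),\qquad u=\frac1J\sum_{j<J-\sqrt J}\psi_j,$$
$$\widehat w=\sum_{i\le3\eta_1n}\binom niu^i(1-u)^{n-i},\qquad n=\lfloor\tfrac\kappa2\log K\rfloor .$$
The real measure $w$ has total variation at most $3^n$ and support of radius $o(K)$. Put $G=w*F_{J,a}$. This gives (a).

We have $0\le\widehat w\le1$. Hoeffding's inequality gives $1-\widehat w\le K^{-c}$ where $u\le2\eta_1$, and $\widehat w\le K^{-c}$ where $u\ge4\eta_1$. By Lemma 5, $\sigma(u>2\eta_1)\ll J^{-A}$. Plancherel's theorem and summation over $I$ give (b).

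For (c) let $d\varpi=\langle I\rangle^8K^{-1}|\widehat G|^2d\xi$ on $I$. Then $\varpi\le C\widehat w^{\,2}\sigma$. Suppose that $E$ has $O(J/D)$ gaps of total length at least $\eta J/10$, where $D$ is large. If $u(\xi)<4\eta_1$, at most $8\eta_1J$ of the $\psi_j(\xi)$ in $u$ exceed $1/2$. So at least $\eta J/20$ intervals $[j,j+k)$ inside the gaps have $\psi_j(\xi)\le1/2$. Lemma 4 then applies with $X\gg J$, giving
$$\varpi(E)\le K^{-c_1},\tag{4.1}$$
where $c_1>0$ does not depend on $D$.

We claim that, for some fixed $r$ and every $1$-separated set of $\Delta=O(K)$,
$$\sum_\Delta|\widehat\varpi(\Delta)|^{2r}\ll K^{\eta/4}.\tag{4.2}$$
This is trivial if $\varpi(I)<K^{-c_1/2}$. Otherwise let $\nu$ be the normalized discretization of $\varpi$ modulo 1, at scale $2^{-h}\asymp1/K$.

Suppose that $\lambda=\nu^{*i}$ has $\|\lambda\|_2^2>2^{-(1-\eta/4)h}$ and satisfies the hypothesis of the inverse theorem. For small $\epsilon_1$, the set $B$ fails to branch at $\eta h/(5D)$ or more indices. Split $B$ into $2^{h/D}$ parts, according to the parity of the dyadic interval of length $2^{-sD}$ containing the point, for each $s$. If $B$ does not branch at $s\geq1$, no distance within a part lies in $(2^{-(s+1)D},2^{-sD})$. Hence (4.1) applies to the lift of each part to $I$, and $\nu(B)\le2^{h/D}K^{-c_1/2}$. This is impossible for small $\epsilon_1$ and large $D_0$.

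Thus each convolution gains $2^{-\epsilon_2h}$ until, for some bounded $r$, we reach $\|\nu^{*r}\|_2^2\ll K^{-1+\eta/4}$. The large sieve inequality gives (4.2). Summing over $I$ by Minkowski's inequality gives (c), with $\delta_1=\eta/(4r)$. ∎

## Section 5. A finite version of Ratner's argument

Let $M,L$ be as in (1.4). We consider triples $z=(m,m',n)$ with $m,m'\sim M$ prime and $n\sim L$, and write $z+l=(m,m',n+l)$. If $mn$ lies in the $j$-tile starting at $t$, put $a_j=a(t)$ and $r_j=mn-t$. Define $a_j',r_j'$ in the same way from $m'n$.

A nonzero integer of size $O(N)$ has $O(1)$ prime factors $m\sim M$. So for $M\le K_j\le L$,
$$\sum_m\#\{t,t'\in T_j\cap[0,4N]:t-t'\in m\mathbb Z+[-1,1]\}\ll(N/K_j)^2.\tag{5.1}$$
Let $\mathcal O(R)$ be the set of $x\in\mathbb Z[\theta]$ all of whose conjugates have modulus at most $R$. For $R\geq1$ it has $O(R^g)$ elements, and the nonzero ones satisfy $|x|\ge R^{-g}$.

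**Proposition 6.** *For every sufficiently small $\kappa>0$ there are $c_2,\delta_0>0$, and a set $\mathcal J$ of $O(1)$ levels with $MN^{\varepsilon/2}\le K_j\le L$, such that the following holds for large $N$.*

*Let $B$ consist of at least $N^{-\delta_0}M^2L$ triples. Then for some $j\in\mathcal J$, after possibly exchanging $m$ and $m'$, there are $S\ge N^{c_2}$ triples $z_i\in B$ with the same $m,m',a_j,a_j'$ and with*
$$r_j(z_i)=r_j(z_1)+K_jx_i+O(N^{-3\kappa}),\qquad r_j'(z_i)=r_j'(z_1)+O(N^{-3\kappa}),$$
*where the $x_i\in\mathcal O(N^\kappa)$ are distinct.*

The idea of following nearby points until only one coordinate has moved comes from [R] and [D-R-S]. Our use of entropy to supply the nearby points is in the spirit of [L].

Separation is measured by the self-affine functions of [D-T] and [Bu]. Let $\iota$ run over the embeddings of $\mathbb Q(\theta)$ with $1<|\theta^\iota|<\theta$. Let $w$ be a word occurring in some $\zeta^n(a)$. Lay it out on $[0,|w|]$ and subdivide it repeatedly according to $\zeta$. At every division point $s$ put $\Phi_w^\iota(s)=s^\iota$. An interval between division points is a union of boundedly many tiles of each size. Hence
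$$|\Phi^\iota_w(s)-\Phi^\iota_w(s')|\ll|s-s'|^{\alpha},\qquad\alpha=\frac{\log|\theta^\iota|}{\log\theta}\in(0,1),\tag{5.2}$$
and $\Phi_w=(\Phi_w^\iota)_\iota$ extends continuously to $[0,|w|]$.

**Lemma 7.** *If $p>0$ and $\Phi_w(s+p)-\Phi_w(s)$ is constant on an interval of length $Y$, then $p\gg Y$.*

**Proof.** Suppose that $p<Y$. On this interval $\Phi_w^\iota$ is a linear function plus a $p$-periodic one. By (5.2), its increments over distances at most $y$ are $O(yY^{\alpha-1}+p^\alpha)$. But an interval of length $y$ contains a tile of comparable length, across which the increment is $\gg y^\alpha$. Take $y=\sqrt{pY}$. ∎

**Proof of Proposition 6.** Let $z$ be uniformly distributed on $B$, and write $\mathbf H$ for entropy. After $\kappa$, we choose in this order $k$ large, $\gamma$ small, $k_1$ large and $\delta_0$ small. Put $W_j=K_j/M$ and $\varrho=N^{-4\kappa}$.

*Step 1. Recurrence.* Let $j_-,j_+$ be the extreme levels with $MN^{\varepsilon/2}\le K_j\le L$. The state $\Theta_j$ records:

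- $m,m',a_j,a_j'$;
- the positions of the two $j_-$-tiles within the $j$-tiles;
- $\l_{}$the integers $\lfloor r_{j_-}/\varrho\rfloor$ and $\lfloor r'_{j_-}/\varrho\rfloor$.

Thus $\Theta_{j+1}$ determines $\Theta_j$, and $\mathbf H(\Theta_{j+k}\mid\Theta_j)\le2k\log\theta+O(1)$.

There are $O(M^4N^{\varepsilon+8\kappa})$ values of $\Theta_{j_-}$. By (5.1), only $O(M^2L)$ pairs of triples have the same $\Theta_{j_+}$. Hence
$$\mathbf H(\Theta_{j_+})\ge\log(M^2L)-2\delta_0\log N-O(1).$$
Since $L/M^2\ge N^{3\varepsilon}$, we obtain
$$\mathbf H(\Theta_{j_+})-\mathbf H(\Theta_{j_-})\ge\varepsilon\log N.\tag{5.3}$$
Cut $[j_-,j_+]$ into $\lceil2/\kappa\rceil$ nearly equal ranges, and let $\mathcal J$ consist of their left endpoints. On one range $[j_0,j_1]$ the average increment of $\mathbf H(\Theta_j)$ is at least $\varepsilon\log\theta$. Put $K=K_{j_0}$ and $R=\theta^{j_1-j_0}\le N^{\kappa/2}$. Then $\log R\asymp\kappa\log N$, and a proportion $\gg\varepsilon$ of the levels in this range satisfy
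$$\mathbf H(\Theta_{j+k}\mid\Theta_j)\ge\tfrac12\varepsilon k\log\theta.\tag{5.4}$$

Fix such a $j$ and put $Y=\theta^k$. Let $w$ be the shortest word of $j$-tiles with $|w|\ge10Y$ that starts with the tile containing $mn$. Define $w'$ from $m'n$. Let $\Phi$ be the restriction of $(\Phi_w,\Phi_{w'})$ to $[0,Y]$.

Specify the types of the $(j+k)$-tile containing $mn$ and of boundedly many successors. By Lemma 7, $\Phi$ then leaves $O(1)$ positions for the $j$-tile. The same holds for $m'n$. Hence $\mathbf H(\Theta_{j+k}\mid\Theta_j,\Phi)=O(1)$ independently of $k$. For large $k$, (5.4) gives $\mathbf H(\Phi\mid\Theta_j)\ge1$.

Let $\tilde z$ be a copy of $z$, conditionally independent given $\Theta_j$. Since $\Phi$ takes $O_k(1)$ values,
$$\mathbf P(\Phi\ne\tilde\Phi)\ge c_3=c_3(k)>0.\tag{5.5}$$

*Step 2. Typical levels.* Suppose that a probability measure is at most $O(N^{\delta_0})$ times a reference probability measure, and that $\mathcal P_j$ are partitions becoming coarser as $j$ increases. Compare the two conditional laws of $\mathcal P_{j-k_1}$ given $\mathcal P_{j+k_1}$. By the chain rule, their relative entropies sum over $j$ to at most $2k_1\delta_0\log N+O(1)$. Take $\delta_0$ small. By Pinsker's inequality, the two laws are then on average as close as we wish in total variation, except at an arbitrarily small proportion of $j\in[j_0,j_1]$. We apply this twice.

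(i) A $j$-*cell* consists of fixed $m,m'$ and a dyadic interval of integers $n$, of length in $(W_j/2,W_j]$. Let $I_j$ be the $j$-cell containing $z$. Compare with counting measure on the $j_1$-cells meeting $n\sim L$, for all integers $m,m'\sim M$. It follows that, for most $j$, the cell $I_{j-k_1}$ is nearly uniformly distributed in $I_{j+k_1}$.

(ii) Let $Z\subset[N,4N]$ be the union of the $j_0$-tiles having a given position in a $j_1$-tile of given type. Let $\chi(x)$ be the indicator of $\operatorname{dist}(e^x,Z)\le K$. Then
$$|\widehat\chi(\xi)|\ll\min(R^{-1},N/|\xi|),\qquad\|\chi\|_2^2\ll R^{-1}.$$
Van der Corput's estimates [I-K, Ch. 8] give, for the sum over all integers $m\sim M$,
$$\sum_{m\sim M}m^{2\pi i\xi}\ll\frac M{1+|\xi|}+M^{1-c(\varepsilon)}\qquad(|\xi|\le N^3).$$
Since $K\ge2M$, Plancherel's theorem yields, for small $\kappa$,
$$\sum_{n\sim L}\Big(\sum_{m\sim M}1_Z(mn)\Big)^2\ll L\int|\widehat\chi(\xi)|^2\Big|\sum_{m\sim M}m^{2\pi i\xi}\Big|^2d\xi\ll\frac{M^2L}{R^2}.$$
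By Cauchy's inequality, each pair of positions of the two $j_0$-tiles has probability $O(N^{\delta_0}R^{-2})$. Compare this with two independent uniform points in the $j_1$-tiles. Include in the partitions the boundedly many values of $m/M$ and $m'/M$ to precision $\theta^{-k_1}$. It follows that for most $j$, given these values and the tile types, $(r_j/K_j,r_j'/K_j)$ is nearly uniform at resolution $\theta^{-k_1}$.

There remain $\gg\varepsilon\log R$ levels satisfying (5.4), (i) and (ii). Let $j$ be one of them, at distance at least $\sqrt{\log N}$ from $j_0$ and $j_1$.

*Step 3. One coordinate separates first.* Let $b$ be the largest number at most $10Y$ such that $\Phi_w=\Phi_{\tilde w}$ on $[0,b]$. Define $b'$ from $w',\tilde w'$. These numbers belong to a finite set depending only on $k$. The two orbits reach them at the nonnegative times
$$l_*=\frac{bK_j-r_j}m,\qquad l_*'=\frac{b'K_j-r_j'}{m'}.$$
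Here we round $r_j,r'_j$ to values determined by $\Theta_j$, so that everything is symmetric in $z,\tilde z$.

Apply (ii) to each possible pair $b,b'$. With our order of choices, the probability that $|l_*-l_*'|<\gamma W_j$ is less than $c_3/2$. By (5.5), with probability at least $c_3/2$,
$$\min(b,b')\le Y\quad\text{and}\quad|l_*-l_*'|\ge\gamma W_j.\tag{5.6}$$

Say $l_*<l_*'$. Then $b\le3Y$. Choose, once for each unordered pair of words, a point $s_0\in(b,b+\gamma/2)$ and an embedding $\iota$ with $\Phi_w^\iota(s_0)\ne\Phi_{\tilde w}^\iota(s_0)$. Put $l_0=\lfloor(s_0K_j-r_j)/m\rfloor$.

For large $k_1$, every integer $l$ with $|l-l_0|\le3W_{j-k_1}$ lies between $0$ and $l_*'$. We claim that for these $l$,
$$\begin{aligned}r_{j_0}(\tilde z+l)-r_{j_0}(z+l)&=Kx+O(\varrho),&&x\in\mathcal O(C\theta^{j-j_0}),\quad|x^\iota|\asymp|\theta^\iota|^{j-j_0},\\ r'_{j_0}(\tilde z+l)-r'_{j_0}(z+l)&=Kx'+O(\varrho),&&x'\in\mathcal O(C\log N),\end{aligned}\tag{5.7}$$
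with constants independent of $k_1$.

Indeed, $x$ is the difference of the lengths of two prefixes of $\zeta^{j-j_0}(w)$ and $\zeta^{j-j_0}(\tilde w)$, namely the complete $j_0$-tiles passed so far. Thus $|x|\ll1$. With $s=(r_j+ml)/K_j$, (5.2) gives
$$x^\iota=(\theta^\iota)^{j-j_0}\big(\Phi^\iota_w(s)-\Phi^\iota_{\tilde w}(s)\big)+O(1).$$
Since $s$ is close to $s_0$, the first line of (5.7) follows. For $x'$ the difference in parentheses vanishes in every expanding embedding. In an embedding sending $\theta$ into the closed unit disc, the length of a prefix is $O(\log N)$, because it consists of boundedly many tiles of each level. This proves (5.7).

Call the coordinate that separates first, together with $\iota$, the *kind* of the separation. There are at most $2g$ kinds.

*Step 4. Accumulating the separations.* Fix a kind, say the first coordinate and $\iota$. Let $U_j$ be the set of all $(Kx+e,Kx'+e')$ with
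$$x\in\mathcal O(\theta^{j-j_0}),\quad|x^\iota|\le|\theta^\iota|^{j-j_0},\quad x'\in\mathcal O((j-j_0)\log^2N),\quad|e|,|e'|\le(j-j_0+1)\varrho .$$
For fixed $m,m'$, round the pairs $(r_{j_0},r'_{j_0})$ of the triples in $B$ to $\varrho\mathbb Z^2$. For any $z$, whether in $B$ or not, let $\mathcal N_j(z)$ count the distinct rounded pairs in $(r_{j_0},r'_{j_0})(z)+U_j$. Then $\mathcal N_j$ increases with $j$, and $\mathcal N_{j_0}\ge1_B$.

In the situation of (5.7), for large $k_1$,
$$\mathcal N_{j+k_1}(z+l)\ge\mathcal N_{j-k_1}(z+l)+\mathcal N_{j-k_1}(\tilde z+l).\tag{5.8}$$
To see this, note that the two smaller sets lie in the larger one. They are disjoint: the elements of $\mathbb Z[\theta]$ describing their first coordinates differ in the embedding $\iota$, so these coordinates are $\gg KR^{-g}$ apart.

Write $\mathcal N_j(I)=\sum_{z\in I}\mathcal N_j(z)$ and
$$\Psi_j=\mathbf E\log\frac{\mathcal N_j(I_j)}{|B\cap I_j|}.$$
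We have $\Psi_{j_0}\ge0$, and $\Psi_j$ increases by concavity of the logarithm.

For a $(j-k_1)$-cell $I$, let $3I$ be its union with its two neighbours. Call $I$ *favoured* if $3I$ lies in one $(j+k_1)$-cell and
$$(\mathcal N_{j+k_1}-\mathcal N_{j-k_1})(3I)\ge\mathcal N_{j-k_1}(I).$$
For every $(j+k_1)$-cell $I^+$ we then have
$$\mathcal N_{j+k_1}(I^+)\ge\sum_{I\subset I^+}\big(1+\tfrac131_{I\text{ favoured}}\big)\mathcal N_{j-k_1}(I).$$
Concavity gives
$$\Psi_{j+k_1}-\Psi_{j-k_1}\ge\log(4/3)\,\mathbf P(I_{j-k_1}\text{ is favoured}).\tag{5.9}$$

On the event (5.6), let $I$ and $\tilde I$ be the $(j-k_1)$-cells of $z+l_0$ and $\tilde z+l_0$. By symmetry, with probability at least $c_3/4$ this event occurs with $\mathcal N_{j-k_1}(\tilde I)\ge\mathcal N_{j-k_1}(I)$, for the relevant kind. Summing (5.8) over $\tilde z+l\in\tilde I$ then gives the inequality required of a favoured cell.

Recall that $l_0\ll YW_j$. By (i), after losing probability at most $c_3/8$ we may also assume that $3I\subset I_{j+k_1}$, and that every $(j-k_1)$-cell of $I_{j+k_1}$ contains at least half its proportional share of $B$. In that case $I$ is favoured and carries a proportion $\gg\theta^{-2k_1}$ of $B\cap I_{j+k_1}$. So for some kind the probability in (5.9) is $\gg c_3\theta^{-2k_1}$.

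Choose the most frequent kind and residue of $j$ modulo $2k_1$, and sum (5.9). We get $\Psi_{j_1}\ge c_4\log N$, with $c_4>0$ independent of $\delta_0$. On the other hand,
$$\Psi_{j_1}\le\log\max\mathcal N_{j_1}+\log\mathbf E\frac{|I_{j_1}|}{|B\cap I_{j_1}|}\le\log\max\mathcal N_{j_1}+\delta_0\log N+O(1).$$
Thus some translate of $U_{j_1}$ contains at least $N^{c_4/2}$ rounded pairs. Each $(x,x')$ accounts for $O(\log^2N)$ of them, and $x'$ has $(\log N)^{O(1)}$ values. Fixing $x'$ and the two tile types proves the proposition, with $j=j_0$ and $c_2=c_4/3$. ∎

## Section 6. The bilinear sums

We prove (1.4). By Cauchy's inequality it suffices to show that, for every $A$,
$$\sum_{m,m'}\Big|\sum_{n\sim L}F(mn)F(m'n)\Big|\ll M^2L(\log N)^{-A}.\tag{6.1}$$
Choose $\kappa$ admissible in Proposition 6, with $(g+6)\kappa<\varepsilon/6$. For $j\in\mathcal J$ take the functions $G_{j,a}$ of Proposition 3, with $\eta=c_2/2$ and exponent $2A$. We abbreviate $K=K_j$, $W=K/M$ and $G=G_{j,a}$.

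First we check that sampling modulo $m$ usually preserves correlations. For $x\in\mathcal O(2N^\kappa)$ put $H(s)=G(s)G(s+Kx)$ and
$$E_m(r)=\sum_{l\in\mathbb Z}H(r+ml)-\frac1m\sum_{l\in\mathbb Z}H(r+l).$$
The large sieve for prime moduli gives
$$\sum_mm\int_0^m\big(|E_m|^2+|E_m'|^2\big)\,dr\ll(K+M^2)KN^{4\kappa}.$$
Call $(m,b\bmod m)$ irregular if $|E_m|>N^{-\kappa}W$ somewhere on $[b,b+1]$, for some $a$ and $x$. The number of irregular pairs is
$$\ll M^2N^{(g+6)\kappa}(M^{-1}+W^{-1})\ll M^2N^{-\varepsilon/3}.$$
Call a triple irregular if $(m,\lfloor r_j\rfloor)$ or $(m',\lfloor r_j'\rfloor)$ is irregular for some $j\in\mathcal J$. Since $r_j\equiv-t\pmod m$, Cauchy's inequality and (5.1) show that there are $O(N^{-\varepsilon/6}M^2L)$ irregular triples.

For fixed $m,m'$, a $j$-*overlap* is the set of $n$ for which $mn$ and $m'n$ lie in two given $j$-tiles. Put
$$C_j(z)=\sum_{l\in\mathbb Z}G_{j,a_j}(r_j+ml)\,F_{j,a_j'}(r_j'+m'l),$$
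and define $C_j'$ by exchanging the two coordinates. These numbers depend only on the overlap. Let $B$ be the set of regular triples with $|C_j|,|C_j'|>N^{-\delta}K_j/M$ for all $j\in\mathcal J$.

We claim that $|B|<N^{-\delta_0}M^2L$ if $\delta>0$ is small. Otherwise take $z_1,\dots,z_S$ from Proposition 6, and put
$$X_i(l)=G(r_j(z_i)+ml).$$
Up to $O(N^{-\kappa}W)$, the $C_j(z_i)$ are the inner products of the $X_i$ with a single sequence of squared norm $O(W)$. So for suitable signs $\epsilon_i$,
$$S^2N^{-2\delta}W\ll\Big\|\sum_i\epsilon_iX_i\Big\|_{\ell^2}^2.$$
Put $V=\sum_i\epsilon_iG(r_j(z_i)+\cdot)$. Expanding the square and using regularity, we see that the right side equals
$$\frac1m\sum_{l\in\mathbb Z}V(l)^2+O(S^2N^{-\kappa}W).$$
Now $\sum V(l)^2\le\|V\|_2^2+2\|V\|_2\|V'\|_2$. The $r_j(z_i)$ are $1$-separated, so Proposition 3 gives
$$\|V'\|_2^2\ll S^2K,\qquad\|V\|_2^2\ll S^2K\big(K^{-\delta_1}+K^\eta/S\big).$$
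Therefore
$$N^{-2\delta}\ll N^{-\kappa}+K^{-\delta_1/2}+N^{-c_2/4}.$$
This is false for small $\delta$, which proves the claim.

Every regular triple outside $B$ lies in an overlap for which $C_j$ or $C_j'$ is at most $N^{-\delta}W$ in modulus. Overlaps are nested, so the maximal ones with this property are disjoint. For each $m,m'$ at most two of them cross the ends of $(L,2L]$, and these have length $O(L/M)$. The others cover all but $O(N^{-c}M^2L)$ triples.

Consider one of these overlaps, with tiles starting at $t,t'$ and with, say, $C_j$ small. The sum of $F(mn)F(m'n)$ over it is
$$\ll N^{-\delta}W+1+\sum_{n\in\mathbb Z}|(F_{j,a(t)}-G_{j,a(t)})(mn-t)|\,|F_{j,a(t')}(m'n-t')|.$$
There are $O(L/W)$ overlaps of level $j$ for each $m,m'$, so the first two terms are acceptable.

In the third term, sum first over $t'$ and $m'$. Then use that an integer of size $\asymp N$ is of the form $mn$ in $O(1)$ ways. The total is
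$$\ll M\sum_t\sum_{l\in\mathbb Z}|(F_{j,a(t)}-G_{j,a(t)})(l-t)|\ll MN(\log N)^{-A},$$
by Proposition 3(b), since there are $O(N/K)$ values of $t$. This proves (6.1), and with it Theorems 2 and 1. ∎

## Section 7. Some further comments

The proof gives (2.1) for every self-similar tiling of the line satisfying (1.2), whether or not it comes from a surface. It gives no rate there, because the sieve needs $\varepsilon\to0$ and (3.1) is ineffective. Hypothesis (1.2) enters through Lemmas 1 and 7, and we make no claim for Pisot or Salem dilatations.

The exponent $1/3$ comes from (5.3). An orbit segment of length $M$ has about $M$ possible shapes, so a pair of segments has about $M^2$, and we need $L>M^2$. For a horocycle flow one segment already has about $M^3$ shapes. Counting alone then falls well short of the ranges required in Section 2, and the question raised in [B-S-Z] needs a further idea.

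## References

[B] J. Bourgain, *On the correlation of the Moebius function with rank-one systems*, J. Anal. Math. 120 (2013).

[B-S-Z] J. Bourgain, P. Sarnak and T. Ziegler, *Disjointness of Mobius from horocycle flows*, arXiv:1110.0992.

[Bu] A. Bufetov, *Finitely-additive measures on the asymptotic foliations of a Markov compactum*, Moscow Math. J. 14 (2014).

[Bu-So] A. Bufetov and B. Solomyak, *On the modulus of continuity for spectral measures in substitution dynamics*, Adv. Math. 260 (2014).

[C-Z] P. Corvaja and U. Zannier, *On the rational approximations to the powers of an algebraic number*, Acta Math. 193 (2004).

[D-F-I] W. Duke, J. Friedlander and H. Iwaniec, *Equidistribution of roots of a quadratic congruence to prime moduli*, Ann. of Math. 141 (1995).

[D-M-S] M. Drmota, C. Müllner and L. Spiegelhofer, *Primes as sums of Fibonacci numbers*, arXiv:2109.04068.

[D-R-S] A. del Junco, M. Rahe and L. Swanson, *Chacon's automorphism has minimal self joinings*, J. Anal. Math. 37 (1980).

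[D-T] J.-M. Dumont and A. Thomas, *Systèmes de numération et fonctions fractales relatifs aux substitutions*, Theoret. Comput. Sci. 65 (1989).

[E] J.-H. Evertse, *On sums of S-units and linear recurrences*, Compositio Math. 53 (1984), 225–244.

[F-K-R] G. Forni, A. Kanigowski and M. Radziwiłł, *Horocycle flow at product of two primes*, arXiv:2409.16687.

[F-L-P] A. Fathi, F. Laudenbach and V. Poénaru, *Travaux de Thurston sur les surfaces*, Astérisque 66–67 (1979).

[G-T] B. Green and T. Tao, *The Möbius function is strongly orthogonal to nilsequences*, Ann. of Math. 175 (2012).

[I-K] H. Iwaniec and E. Kowalski, *Analytic Number Theory*, AMS Colloq. Publ. 53 (2004).

[K-L-R] A. Kanigowski, M. Lemańczyk and M. Radziwiłł, *Prime number theorem for analytic skew products*, arXiv:2004.01125.

[L] E. Lindenstrauss, *Invariant measures and arithmetic quantum unique ergodicity*, Ann. of Math. 163 (2006).

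[M-R] C. Mauduit and J. Rivat, *Sur un problème de Gelfond: la somme des chiffres des nombres premiers*, Ann. of Math. 171 (2010).

[Mu] C. Müllner, *Automatic sequences fulfill the Sarnak conjecture*, Duke Math. J. 166 (2017).

[R] M. Ratner, *Horocycle flows, joinings and rigidity of products*, Ann. of Math. 118 (1983).

[R-S] E. Rossi and P. Shmerkin, *On measures that improve $L^q$ dimension under convolution*, Rev. Mat. Iberoam. 36 (2020).

[S-U] P. Sarnak and A. Ubis, *The horocycle flow at prime times*, J. Math. Pures Appl. 103 (2015).

[Sh] P. Shmerkin, *On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions*, Ann. of Math. 189 (2019).

[So] B. Solomyak, *Dynamics of self-similar tilings*, Ergodic Theory Dynam. Systems 17 (1997).

[Ve] W. Veech, *Teichmüller curves in moduli space, Eisenstein series and an application to triangular billiards*, Invent. Math. 97 (1989).
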